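\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sing}{\textup{Sing}}
\newcommand{\Reg}{\textup{Reg}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\BB}{\mathbf{B}}

\title[Quasi-monotonicity for fully nonlinear obstacle problems]{A quasi-monotonicity formula for fully nonlinear parabolic obstacle problems and applications to the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
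We prove a Monneau type quasi-monotonicity formula for time-monotone solutions of fully nonlinear parabolic obstacle problems, and deduce that blow-ups at singular points are unique. For smooth data and strictly increasing solutions, we show that the singular set has a $C^1$ stratification and locally finite $(n-1)$-dimensional parabolic Hausdorff measure, and that it is empty at almost every time if $n\le3$. This answers questions of Audrito and Kukuljan.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The purpose of this paper is to describe the singular part of the free boundary in the one-phase Stefan problem with fully nonlinear diffusion, by means of a quasi-monotonicity formula built on a linear operator with constant coefficients. Let $\Omega\subset\R^n$ be open, $n\ge2$, let $I$ be an open interval and $\cU:=\Omega\times I$. We consider solutions of
\begin{equation}\label{e:obstacle}
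F(\nabla^2u,x)-\partial_tu=f(x)\chi_{\{u>0\}},\qquad u\ge0,\qquad\partial_tu\ge0\qquad\text{a.e. in }\cU
\end{equation}
in the class $W^{2,1}_{\infty,loc}(\cU)$, that is with $u$, $\nabla u$, $\nabla^2u$ and $\partial_tu$ locally bounded. For smooth data every strong solution has this regularity (cf. \cite[Theorem~5.1]{AK}). The operator $F$, defined on symmetric matrices, and the function $f$ satisfy:
\begin{itemize}
\item[(H1)] for every $x\in\Omega$ the function $F(\cdot,x)$ is convex and of class $C^1$, $F(0,x)=0$, and $\Lambda^{-1}\Id\le D_MF\le\Lambda\,\Id$ for some constant $\Lambda\ge1$;
\item[(H2)] $f\ge c_0>0$, and $F$ and $f$ are Dini-continuous in $x$: for $M$ in any bounded set and $x,y$ in any compact subset of $\Omega$,
\[
|F(M,x)-F(M,y)|+|f(x)-f(y)|\le\omega(|x-y|),\qquad\int_0^1\frac{\omega(r)}{r}\,dr<\infty,
\]
where $\omega$ is nondecreasing and may depend on the two sets.
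\end{itemize}
To estimate the size of the singular set we shall also ask that
\begin{itemize}
\item[(H3)] $F$ and $f$ are of class $C^\infty$;
\item[(H4)] $\partial_tu>0$ in $\{u>0\}$.
\end{itemize}

We write $X=(x,t)$, $Q_r(X):=B_r(x)\times(t-r^2,t]$ and $\Gamma_u:=\partial\{u>0\}\cap\cU$. The singular set $\Sing(u)$ consists of the points $X\in\Gamma_u$ such that $|\{u=0\}\cap Q_r(X)|=o(r^{n+2})$ as $r\downarrow0$, and $\Reg(u):=\Gamma_u\setminus\Sing(u)$. Finally, we set
\[
\cP(x_0):=\big\{p(x)=\tfrac12\langle Ax,x\rangle:\ A\ge0,\ F(A,x_0)=f(x_0)\big\}.
\]
Our first result is the uniqueness of blow-ups.

\begin{theorem}\label{t:unique}
Assume (H1)-(H2), and let $u$ solve \eqref{e:obstacle}. For every $X_0=(x_0,t_0)\in\Sing(u)$ there is a polynomial $p_{X_0}\in\cP(x_0)$ such that
\begin{equation}\label{e:expansion}
u(x_0+x,t_0+t)=p_{X_0}(x)+o(|x|^2+|t|)\qquad\text{as }(x,t)\to0.
\end{equation}
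\end{theorem}

The strata $S_k:=\{X\in\Sing(u):\dim\ker\nabla^2p_X=k\}$, $0\le k\le n-1$, are therefore well defined. We denote by $\cH^k_{par}$ the Hausdorff measure associated with the parabolic norm $\|X\|:=(|x|^2+|t|)^{1/2}$.

\begin{theorem}\label{t:strata}
Assume (H1)-(H4), and let $u$ solve \eqref{e:obstacle}. Then
\begin{itemize}
\item[(i)] the map $X\mapsto p_X$ is continuous on $\Sing(u)$, and \eqref{e:expansion} is uniform on compact subsets of $\Sing(u)$;
\item[(ii)] in a neighbourhood of any point of $S_k$, the set $\Sing(u)$ is contained in a $k$-dimensional submanifold of $\R^{n+1}$ of class $C^1$;
\item[(iii)] that neighbourhood can be chosen so that it meets $\Sing(u)$ in a set of finite $\cH^k_{par}$ measure; in particular, $\Sing(u)$ has locally finite $\cH^{n-1}_{par}$ measure;
\item[(iv)] if $k\ge1$, the projection of $S_k$ on the time axis is $\cH^{k/2}$-negligible; if $k\ge2$, then $\cH^{k-2}(\{x:(x,t)\in S_k\})=0$ for a.e.\ $t$.
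\end{itemize}
In particular, if $n\le3$, for almost every time the free boundary has no singular points and is of class $C^\infty$.
\end{theorem}

The exponent $n-1$ in (iii) is optimal, since already for the heat operator the singular set can be $(n-1)$-dimensional at a single time (cf. \cite{FRS}).

For the heat operator the theory goes back to Caffarelli \cite{Caf77,Caf78}. Blanchet \cite{Bla} and Lindgren and Monneau \cite{LM} proved the uniqueness of singular blow-ups through monotonicity formulas. For $f\equiv1$, Figalli, Ros-Oton and Serra \cite{FRS} showed that $\Sing(u)$ has parabolic dimension at most $n-1$, and that in $\R^3$ the singular times have dimension at most $1/2$. Colombo \cite{Col} then proved smoothness at almost every time in $\R^4$, by way of a sharp quadratic cleaning estimate. The dimension bound $n-1$ has recently been extended to Lipschitz $f$ by Mart\'inez and Ros-Oton \cite{MR}.

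Much less is known for fully nonlinear operators, for which those formulas are not available. In the stationary case, with $F=F(M)$ of class $C^{1,\alpha}$ and $f\equiv1$, Savin and Yu \cite{SY} obtained uniqueness of blow-ups and stratification by an improvement of flatness scheme. Problem \eqref{e:obstacle} was studied under (H1)-(H3) by Audrito and Kukuljan \cite{AK}, who proved that $\Reg(u)$ is smooth. When (H4) holds and $F$ does not depend on $x$, they also showed that $\Sing(u)$ is locally contained in an $(n-1)$-dimensional Lipschitz manifold, and that almost all of its time slices have dimension at most $n-2$. In \cite[Section~1.1]{AK} they list four open problems: the uniqueness of singular blow-ups, a better regularity of the covering manifold, the sharp bound on the parabolic dimension, and generic smoothness in the sense of \cite{FRS}. Theorems~\ref{t:unique} and \ref{t:strata} settle the first three in every dimension. As for the fourth, they give smoothness at almost every time for $n\le3$, the range covered by \cite{FRS}. Theorem~\ref{t:unique} also applies to stationary solutions, under weaker hypotheses than those of \cite{SY}. We do not obtain rates of convergence as in \cite{SY}, nor the finer bounds on singular times known for the heat operator from \cite{FRS,Col}.

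The idea we start from is that of Focardi, Geraci and Spadaro \cite{FGS}, which in turn develops computations of Monneau \cite[Section~6]{Mon}. To treat linear operators with Sobolev coefficients, they freeze the operator, keep the monotone quantities of the frozen problem, and estimate what is left by scale invariant $W^{2,p}$ bounds. We freeze $F$ in the Hessian variable as well. The new difficulty is that the nonlinear remainder is not small: it can be as large as the contribution of the contact set itself. However, it is nonnegative by convexity, and the $W^{2,p}$ estimates show that it concentrates where the approximating polynomial vanishes. We therefore choose a quantity for the frozen operator whose kernel is positive on that set, so that the remainder has the favourable sign. Since this quantity depends on the polynomial at which we freeze, it controls the rescalings only as long as they stay close to that polynomial. We overcome this by freezing at a blow-up of maximal rank. The linearization around a quadratic solution is also the first step in \cite{SY}, and the idea of following the quadratic part of a solution from scale to scale is used in \cite{ASW}.

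Theorem~\ref{t:strata} needs one more ingredient, a lower bound by $-C\partial_tu$ for the space-time Hessian of $u$. For the heat operator the bounds $\nabla^2u\ge-C\partial_tu\,\Id$ and $\partial_{tt}u\ge-C$ are in \cite[Section~3]{FRS}. We combine the barrier used there with the three-point technique of Ishii and Lions \cite{IL}.

The paper is organized as follows. Section~\ref{s:prel} gathers the known results we use and the basic properties of blow-ups. The quasi-monotonicity formula is proved in Section~\ref{s:q-mon}, and the two theorems above in Section~\ref{s:applications}.

\section{Preliminaries}\label{s:prel}

From now on $u$ solves \eqref{e:obstacle} and (H1)-(H2) are in force. All arguments are local. The modulus $\omega$ is the one associated with a local bound for $\nabla^2u$, and constants $C,c>0$ may depend on $u$, $F$, $f$ and on the compact set where we work. We write $a:M:=\tr(aM)$ and $Q_r:=Q_r(0)$, and $\mathcal M^+$ is Pucci's maximal operator with constants $\Lambda^{-1},\Lambda$. Note that $D_MF$ is jointly continuous, because pointwise convergence of convex $C^1$ functions to a $C^1$ function implies locally uniform convergence of the gradients.

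We recall that $W^{2,1}_\infty$ functions satisfying a uniformly parabolic inequality a.e.\ satisfy it in the viscosity sense, and that solutions are stable under locally uniform convergence when the right hand sides converge in $L^{n+1}_{loc}$ (cf. \cite{CKS}). We shall use the following interior estimates (cf. \cite{Wang}, and also \cite[Proposition~4.34]{IS} for the first one).

\begin{proposition}\label{p:interior}
Let $0<\theta<1$, and let $F_0=F_0(M)$ be convex and uniformly elliptic with $F_0(0)=0$. The following holds with constants depending only on $n$, $\theta$ and the ellipticity.
\begin{itemize}
\item[(a)] If $z\in C(Q_1)$ and $\mathcal M^+(\nabla^2z)-\partial_tz\ge-\kappa$, with $\kappa\ge0$, then $\sup_{Q_\theta}z\le C(\|z^+\|_{L^1(Q_1)}+\kappa)$.
\item[(b)] If $w\in W^{2,1}_\infty(Q_1)$ and $F_0(\nabla^2w)-\partial_tw=g$, then $\|\nabla^2w\|_{L^2(Q_\theta)}\le C(\|w\|_{L^\infty(Q_1)}+\|g\|_{L^\infty(Q_1)})$.
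\item[(c)] If $w$ is a viscosity solution of $F_0(\nabla^2w)-\partial_tw=g$ in $Q_1$ with $g$ constant, then $\nabla^2w$ and $\partial_tw$ are H\"older continuous in $Q_\theta$, with norms at most $C(\|w\|_{L^\infty(Q_1)}+|g|)$.
\end{itemize}
\end{proposition}

Since $u\ge0$ and $u\in W^{2,1}_{\infty,loc}$, the gradient $\nabla u$ is continuous, and locally $|\nabla u|\le C\sqrt u$. Hence
\begin{equation}\label{e:growth}
|u(Y)-u(X)|\le C\sqrt{u(X)}\,\|Y-X\|+C\|Y-X\|^2.
\end{equation}
We denote rescalings by
\[
u_{X_0,r}(x,t):=r^{-2}u(x_0+rx,t_0+r^2t),\qquad v_r(x,t):=r^{-2}v(rx,r^2t).
\]

\begin{lemma}\label{l:difference}
Let $v$ be a rescaling of $u$, let $\theta>0$, $c\ge0$, and $z(x,t):=v(x,t)-v(x,t-\theta)$. Then $z\ge0$, and $\tilde z:=(z-c)^+$ satisfies $\mathcal M^+(\nabla^2\tilde z)-\partial_t\tilde z\ge0$ in the viscosity sense.
\end{lemma}

\begin{proof}
The sign of $z$ follows from $\partial_tu\ge0$. If $z(x,t)>0$ then $v(x,t)>0$, so the right hand side of the equation at $(x,t)$ is not smaller than at $(x,t-\theta)$. By subtraction, $\mathcal M^+(\nabla^2z)-\partial_tz\ge0$ a.e.\ in $\{z>0\}$, which gives the claim.
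\end{proof}

\begin{lemma}[Blow-ups]\label{l:blowup}
Let $X_j\in\Gamma_u$, $X_j\to X_0\in\Gamma_u$, and $r_j\to0$. Up to a subsequence, $u_{X_j,r_j}$ converges locally uniformly in $\R^{n+1}$ to a function $v$. If $O\subset\R^{n+1}$ is open and $\chi_{\{u_{X_j,r_j}=0\}}\to0$ in $L^1_{loc}(O)$, then
\begin{equation}\label{e:limit}
F(\nabla^2v,x_0)-\partial_tv=f(x_0)
\end{equation}
in $O$. If \eqref{e:limit} holds in $\{t<0\}$, then $v\in\cP(x_0)$. In particular, all blow-ups at a point $X_0\in\Sing(u)$ belong to $\cP(x_0)$.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{e:growth}, and the limit satisfies $0\le v\le C\|X\|^2$ and $0\le\partial_tv\le C$. Equation \eqref{e:limit} follows from (H2) and stability.

Suppose that \eqref{e:limit} holds in $\{t<0\}$. We apply Proposition~\ref{p:interior}(c) to $v_R$ and let $R\to\infty$, to find that $\nabla^2v$ and $\partial_tv$ are constant there. By the growth bound, $v=\frac12\langle Ax,x\rangle+mt$ for $t\le0$. The conditions $v\ge0$ and $\partial_tv\ge0$ force $A\ge0$ and $m=0$. Finally, for $\theta>0$ the function $v(x,t)-v(x,t-\theta)$ is bounded and nonnegative, it vanishes for $t\le0$, and it is a subsolution by Lemma~\ref{l:difference}. Comparison with $\delta(|x|^2+Ct)$, $\delta\downarrow0$, shows that it vanishes identically. Thus $v$ does not depend on $t$.
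\end{proof}

For smooth data we shall also need the description of the regular set.

\begin{proposition}[{\cite[Theorem~1.1]{AK}}]\label{p:regular}
Assume (H1)-(H3). At each $X_0\in\Gamma_u$ either $u_{X_0,r}\to c(\langle e,x\rangle^+)^2$ for some $c>0$ and some unit vector $e$, or every blow-up is a nonnegative quadratic form in $x$. The points of the first kind form a relatively open subset of $\Gamma_u$, near which $\Gamma_u$ is of class $C^\infty$.
\end{proposition}

Blow-ups are nonzero by the nondegeneracy estimate in \cite{AK}, so the contact set has zero density at the points of the second kind. In view of Lemma~\ref{l:blowup}, the two kinds of points are then exactly $\Reg(u)$ and $\Sing(u)$. In particular, under (H3) the set $\Sing(u)$ is relatively closed in $\cU$.

\section{The quasi-monotonicity formula}\label{s:q-mon}

In this section we fix $X_0\in\Gamma_u$ and $p_0=\frac12\langle A_0x,x\rangle\in\cP(x_0)$. The change of variables $x\mapsto x_0+D_MF(A_0,x_0)^{1/2}x$ preserves (H1)-(H2), up to changing $\Lambda$ and $\omega$, and reduces us to the case
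\begin{equation}\label{e:normal}
D_MF(A_0,x_0)=\Id.
\end{equation}
The frozen operator is then $H:=\Delta-\partial_t$, with adjoint $H^*:=\Delta+\partial_t$. Let $V:=\ker A_0$, and write $x=x'+x''$ with $x'\in V$ and $x''\in V^\perp$. Since $f(x_0)>0$, we have $d:=\dim V^\perp\ge1$.

\subsection{The frozen functional}
Let $G(x,t):=(4\pi|t|)^{-n/2}e^{-|x|^2/(4|t|)}$ for $t<0$, and $G:=0$ for $t\ge0$, so that $H^*G=-\delta_0$. The kernel $K:=-\Delta_{x''}G$ is smooth away from the origin and parabolically homogeneous of degree $-n-2$. It satisfies $H^*K=\Delta_{x''}\delta_0$, and
\begin{equation}\label{e:positive}
K(x',t)=\frac{d}{2|t|}\,G(x',t)>0\qquad\text{for }x'\in V,\ t<0.
\end{equation}
Let $\zeta(x,t):=\zeta_0(|x|)\zeta_0(|t|^{1/2})$, where $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. The function $H^*((1-\zeta)K)$ is smooth and supported in $\overline Q_{1/2}$. We define the linear functional
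\[
\Phi(v):=\int v\,H^*\big((1-\zeta)K\big)\,dX.
\]
As distributions, $H^*((1-\zeta)K)=\Delta_{x''}\delta_0-H^*(\zeta K)$. Therefore
\begin{equation}\label{e:caloric}
\Phi(q)=\Delta_{x''}q(0)\qquad\text{for every polynomial $q$ with }Hq=0.
\end{equation}
For $0<s<1$ set $\zeta^s(x,t):=\zeta(x/s,t/s^2)$. By homogeneity $\Phi(w_s)=\int w\,H^*((1-\zeta^s)K)\,dX$, and an integration by parts gives
\begin{equation}\label{e:increment}
\Phi(w)-\Phi(w_s)=-\int\varphi_s\,Hw\,dX,\qquad\varphi_s:=(\zeta-\zeta^s)K,
\end{equation}
for $w\in W^{2,1}_\infty(Q_1)$. The function $\varphi_s$ is smooth in $\R^{n+1}$ and supported in $\overline Q_{1/2}$.

Let $\cQ(\bar x)$ be the set of all polynomials $q=c+\langle b,x\rangle+\frac12\langle Ax,x\rangle+mt$ such that $F(A,\bar x)-m=f(\bar x)$, with no sign condition. It is closed and invariant under $q\mapsto q_r$. For $\bar X=(\bar x,\bar t)$ we introduce the excess
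\[
E(\bar X,r):=\min_{q\in\cQ(\bar x)}\|u_{\bar X,r}-q\|_{L^1(Q_1)},
\]
and we denote by $A(\bar X,r)$ the Hessian of a minimizer, chosen once and for all.

\subsection{Quasi-monotonicity}
We can now state the main estimate of the paper.

\begin{theorem}[Quasi-monotonicity formula]\label{t:mono}
Assume (H1)-(H2) and \eqref{e:normal}. There are $\rho\in(0,1)$, $N\in\mathbb N$ and $\eta,C_1,C_2>0$ such that the function
\[
\Psi(\bar X,r):=E(\bar X,r)+C_1\sum_{i=0}^{N-1}\Phi(u_{\bar X,\rho^ir})
\]
satisfies
\begin{equation}\label{e:mono}
\Psi(\bar X,r)-\Psi(\bar X,\rho r)\ge\tfrac12E(\bar X,r)-C_2\,\omega(r)
\end{equation}
whenever $\bar X\in\Gamma_u$ and
\begin{equation}\label{e:close}
|\bar X-X_0|\le\eta,\qquad 0<r\le\eta,\qquad\|u_{\bar X,r}-p_0\|_{L^\infty(Q_1)}\le\eta.
\end{equation}
\end{theorem}

\begin{proof}
We write $o(1)$ for quantities which tend to $0$ as $\eta\downarrow0$, uniformly with respect to $\bar X$ and $r$ as in \eqref{e:close}, all other parameters being fixed. Let $v:=u_{\bar X,r}$, let $q$ attain the excess, and set
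\[
w:=v-q,\quad A:=\nabla^2q,\quad m:=\partial_tq,\quad a:=D_MF(A,\bar x),\quad\varepsilon:=E(\bar X,r)+\omega(r).
\]
Since $p_0+(F(A_0,\bar x)-f(\bar x))t\in\cQ(\bar x)$, we have $\varepsilon=o(1)$, $A=A_0+o(1)$ and $a=\Id+o(1)$. By convexity, and since $D_MF$ is bounded and continuous, for every $\sigma>0$ and every $M$
\begin{equation}\label{e:remainder}
0\le\mathcal R(M):=F(A+M,\bar x)-F(A,\bar x)-a:M\le\sigma|M|+C_\sigma|M|^2.
\end{equation}
By (H2), $F(\nabla^2v,\bar x)-\partial_tv=f(\bar x)\chi_{\{v>0\}}+g$ in $Q_1$ with $|g|\le\omega(r)$. We rewrite this as an equation with constant coefficients:
\begin{equation}\label{e:frozen}
\partial_tw-a:\nabla^2w=\nu-\omega(r),\qquad
\nu:=f(\bar x)\chi_{\{v=0\}}+\mathcal R(\nabla^2w)+\omega(r)-g\ge0.
\end{equation}

\smallskip
\emph{Step 1. The total mass of $\nu$.} We claim that
\begin{equation}\label{e:mass}
\int_{Q_{1/2}}\nu\,dX\le C\varepsilon.
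\end{equation}
For $0<\theta<\frac14$ let $z$ be as in Lemma~\ref{l:difference}. Then $z-m\theta=w(x,t)-w(x,t-\theta)$ has norm at most $2\varepsilon$ in $L^1(Q_{3/4})$. Since $z\ge0$, it follows that $m^-\theta\le C\varepsilon$. Proposition~\ref{p:interior}(a), applied to $(z-m^+\theta)^+\le|z-m\theta|$, gives $z\le m^+\theta+C\varepsilon$ in $Q_{2/3}$. Hence
\[
w(x,0)\le w(x,-\theta)+C\varepsilon\qquad\text{for }x\in B_{2/3}.
\]
Averaging in $\theta$ we get $\int_{B_{2/3}}w^+(x,0)\,dx\le C\varepsilon$. Now let $\phi\in C^\infty_c(B_{2/3}\times(-1,1))$ be such that $0\le\phi\le1$ and $\phi=1$ on $Q_{1/2}$. Testing \eqref{e:frozen} with $\phi$ we conclude that
\[
\int_{Q_1}\phi\,\nu\,dX\le C\omega(r)+\int_{B_{2/3}}w^+(x,0)\,dx-\int_{Q_1}w\,(\partial_t\phi+a:\nabla^2\phi)\,dX\le C\varepsilon.
\]

\smallskip
\emph{Step 2. The mass concentrates on $V\times\R$.} We claim that
\begin{equation}\label{e:concentration}
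\int_{Q_{1/2}}|x''|\,\nu\,dX\le C\omega(r)+o(1)\,\varepsilon.
\end{equation}
Fix $\delta\in(0,\frac12)$. As $p_0\ge c|x''|^2$, for $\eta$ small $v$ is positive in $Q_1\cap\{|x''|>\delta/2\}$. In this set
\[
F(A+\nabla^2w,\bar x)-F(A,\bar x)-\partial_tw=g.
\]
We apply Proposition~\ref{p:interior}(a) to $\pm w$, and then (b), on cylinders of size comparable to $\delta$. By a covering argument, the norm of $\nabla^2w$ in $L^2(Q_{1/2}\cap\{|x''|>\delta\})$ is at most $C_\delta\varepsilon$. Using \eqref{e:remainder} where $|x''|>\delta$, and \eqref{e:mass} elsewhere, we obtain
\[
\int_{Q_{1/2}}|x''|\,\nu\,dX\le C\omega(r)+\big(C\delta+C_\delta\sigma+C_{\delta,\sigma}\,\varepsilon\big)\varepsilon.
\]
Choosing first $\delta$, then $\sigma$, and then $\eta$ small proves \eqref{e:concentration}.

\smallskip
\emph{Step 3. The increment of $\Phi$ controls the mass.} For $0<s<\frac14$ let $D_s:=Q_{1/4}\cap\{t<-s^2\}$. We claim that there are $c_s,C_s>0$ such that
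\begin{equation}\label{e:detect}
c_s\int_{D_s}\nu\,dX\le\Phi(v)-\Phi(v_s)+C_s\omega(r)+o(1)\,\varepsilon.
\end{equation}
The difference $q-q_s$ is an affine function of $x$, so $\Phi(q)=\Phi(q_s)$ by \eqref{e:caloric}. By \eqref{e:increment}, \eqref{e:frozen} and an integration by parts,
\[
\Phi(v)-\Phi(v_s)=\int\varphi_s\,\nu\,dX-\omega(r)\int\varphi_s\,dX+\int w\,(a-\Id):\nabla^2\varphi_s\,dX.
\]
The last integral is $o(1)\varepsilon$. We have $\zeta-\zeta^s\ge0$ everywhere and $\zeta-\zeta^s=1$ on $D_s$. Hence \eqref{e:positive} implies that in $Q_{1/2}$
\[
\varphi_s(x,t)\ge\varphi_s(x',t)-C_s|x''|\ge c_s\chi_{D_s}(x,t)-C_s|x''|.
\]
Since $\nu\ge0$, estimate \eqref{e:detect} follows from \eqref{e:concentration}.

\smallskip
\emph{Step 4. Decay of the excess.} Let $U$ be the convolution of $(\nu-\omega(r))\chi_{Q_{1/4}}$ with the forward fundamental solution of $\partial_t-a:\nabla^2$. The latter is nonnegative and has unit integral at each positive time. By Fubini's theorem and \eqref{e:mass},
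\begin{equation}\label{e:potential}
\|U\|_{L^1(Q_1)}\le\int_{Q_{1/4}}|t|\,(\nu+\omega(r))\,dX\le Cs^2\varepsilon+C\omega(r)+\int_{D_s}\nu\,dX.
\end{equation}
In particular $\|U\|_{L^1(Q_1)}\le C\varepsilon$. The function $h:=w-U$ solves $\partial_th=a:\nabla^2h$ in $Q_{1/4}$, and $\|h\|_{L^1(Q_{1/4})}\le C\varepsilon$. Let $T$ be its Taylor polynomial of parabolic degree two at the origin. Then $\partial_tT=a:\nabla^2T$, $|\nabla^2T|\le C\varepsilon$, and $|h-T|\le C\varepsilon\rho^3$ in $Q_\rho$ for every $\rho\le\frac18$.

By the definition of $\mathcal R$, the polynomial $\tilde q:=q+T+\mathcal R(\nabla^2T)\,t$ belongs to $\cQ(\bar x)$. Moreover $\mathcal R(\nabla^2T)=o(1)\varepsilon$ by \eqref{e:remainder}. Using $\tilde q_\rho$ as a competitor we find
\[
E(\bar X,\rho r)\le(C\rho+o(1))\,\varepsilon+\rho^{-n-4}\|U\|_{L^1(Q_1)}.
\]
Together with \eqref{e:potential} and \eqref{e:detect}, this gives
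\[
E(\bar X,\rho r)\le\big(C_0\rho+C_0\rho^{-n-4}s^2+o(1)\big)\varepsilon+\rho^{-n-4}c_s^{-1}\big(\Phi(v)-\Phi(v_s)\big)+C_{\rho,s}\,\omega(r),
\]
where $C_0\ge1$ does not depend on $\rho$ and $s$. We fix $\rho:=1/(8C_0)$, then $s=\rho^N$ so that $C_0\rho^{-n-4}s^2\le\frac18$, and finally $\eta$ so that the term $o(1)$ is at most $\frac14$. With $C_1:=\rho^{-n-4}c_s^{-1}$ we arrive at
\[
E(\bar X,\rho r)\le\tfrac12E(\bar X,r)+C_1\big(\Phi(u_{\bar X,r})-\Phi(u_{\bar X,\rho^Nr})\big)+C_2\,\omega(r),
\]
which is \eqref{e:mono}.
\end{proof}

\begin{corollary}\label{c:drift}
If \eqref{e:close} holds for each of the radii $r,\rho r,\dots,\rho^{k-1}r$, then
\[
|A(\bar X,r)-A(\bar X,\rho^kr)|\le C\Big(|\Psi(\bar X,r)-\Psi(\bar X,\rho^kr)|+E(\bar X,\rho^kr)+\int_0^{r/\rho}\frac{\omega(s)}{s}\,ds\Big),
\]
with $C$ independent of $\bar X$, $r$ and $k$.
\end{corollary}

\begin{proof}
We compare the optimal polynomials at two consecutive scales on the smaller cylinder. By the equivalence of norms on polynomials,
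\[
|A(\bar X,\rho^ir)-A(\bar X,\rho^{i+1}r)|\le C\big(E(\bar X,\rho^ir)+E(\bar X,\rho^{i+1}r)\big).
\]
We sum over $0\le i<k$ and use \eqref{e:mono}, whose left hand side telescopes.
\end{proof}

\section{Free boundary analysis}\label{s:applications}

\subsection{Uniqueness of blow-ups}
We first show that rescalings which stay close to $\cP(x_0)$ cannot move along it. The base point is allowed to vary, in view of Theorem~\ref{t:strata}. Convergence of rescalings is always locally uniform in $\R^{n+1}$.

\begin{proposition}\label{p:rigid}
Assume (H1)-(H2). Let $X_j\in\Gamma_u$, $X_j\to X_0\in\Gamma_u$, and $0<s_j\le r_j\to0$. Let $\mathcal K$ be the set of all subsequential limits of sequences $u_{X_j,\sigma_j}$ with $\sigma_j\in[s_j,r_j]$, and suppose that $\mathcal K\subset\cP(x_0)$. If $u_{X_j,r_j}\to p$ and $u_{X_j,s_j}\to p'$, then $p=p'$.
\end{proposition}

\begin{proof}
Assume that $p\ne p'$. Choose $p_0\in\mathcal K$ whose Hessian $A_0$ has maximal rank, and pass to a subsequence along which $u_{X_j,\sigma_j}\to p_0$, with $\sigma_j\in[s_j,r_j]$. The statement is invariant under linear changes of the space variables, so we may assume \eqref{e:normal}. We use the notation and the constants of Section~\ref{s:q-mon} for this $p_0$.

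At least one of $p$, $p'$ differs from $p_0$. Let $\delta\in(0,\eta)$ be smaller than its distance from $p_0$ in $L^\infty(Q_1)$. By continuity in $r$, for $j$ large there is a closed interval $I_j\subset[s_j,r_j]$, with endpoints $\sigma_j$ and $\sigma_j'$, such that
\[
\|u_{X_j,r}-p_0\|_{L^\infty(Q_1)}\le\delta\qquad\text{for all }r\in I_j,
\]
with equality at $r=\sigma_j'$. Along a further subsequence, $u_{X_j,\sigma_j'}\to p_1\in\mathcal K$ and the order of the two endpoints does not depend on $j$. The matrix $B:=\nabla^2p_1-A_0$ satisfies $0<|B|\le C\delta$.

Let $b_j:=\max I_j$, and let $k_j$ be the least integer such that $\rho^{k_j}b_j<\min I_j$. The ratio of these last two numbers lies in $[\rho,1)$, and $p_0$, $p_1$ are homogeneous. Hence the rescalings at the radii $b_j$ and $\rho^{k_j}b_j$ converge to $p_0$ and $p_1$, in some order. If $u_{X_j,\lambda_j}\to p_i$, then
\[
E(X_j,\lambda_j)\to0,\qquad A(X_j,\lambda_j)\to\nabla^2p_i,\qquad\Psi(X_j,\lambda_j)\to C_1N\,\Phi(p_i).
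\]
Passing to the limit in Corollary~\ref{c:drift}, we obtain
\begin{equation}\label{e:lower}
|B|\le C\,|\Phi(p_1-p_0)|,
\end{equation}
with $C$ independent of $\delta$.

On the other hand, $F(A_0+B,x_0)=F(A_0,x_0)$, so \eqref{e:normal} gives $\tr B=o(|B|)$ as $\delta\downarrow0$. Write the matrices in blocks with respect to $V\oplus V^\perp$:
\[
A_0=\begin{pmatrix}0&0\\0&S\end{pmatrix},\qquad
A_0+B=\begin{pmatrix}B_{11}&B_{12}\\B_{12}^T&S+B_{22}\end{pmatrix},\qquad S>0.
\]
For $\delta$ small, $S+B_{22}\ge S/2$. The rank of $A_0+B$ does not exceed that of $A_0$, so the Schur complement of $S+B_{22}$ vanishes:
\[
B_{11}=B_{12}(S+B_{22})^{-1}B_{12}^T=O(|B|^2).
\]
Thus $\tr B_{22}=\tr B-\tr B_{11}=o(|B|)$. Applying \eqref{e:caloric} to $p_1-p_0+(\tr B)\,t$ we find
\[
\Phi(p_1-p_0)=\tr B_{22}-\Phi(t)\tr B=o(|B|).
\]
For $\delta$ small this contradicts \eqref{e:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:unique}]
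By Lemma~\ref{l:blowup}, blow-ups at $X_0$ exist and belong to $\cP(x_0)$. Consider two of them, obtained along sequences $r_j$ and $s_j$. Passing to a subsequence of $s_j$, we may assume that $s_j\le r_j$. By Proposition~\ref{p:rigid} with $X_j=X_0$, the two blow-ups coincide. Hence $u_{X_0,r}$ converges as $r\downarrow0$, which is \eqref{e:expansion}.
\end{proof}

\subsection{Semiconcavity of the melting time}
In the rest of the paper we assume (H1)-(H4). Fix a point of $\Gamma_u$, which we take to be the origin. Let $\BB_R$ denote Euclidean balls of $\R^{n+1}$ centred there, and fix $R<1$ with $\overline\BB_{5R}\subset\cU$. In $P:=\{u>0\}$ the solution is smooth, and its space-time Hessian satisfies
\begin{equation}\label{e:rough}
|D^2_{x,t}u|\le C/u\qquad\text{in }P\cap\BB_{4R}.
\end{equation}
Indeed, if $r=c\sqrt{u(X)}$ with $c$ small, then by \eqref{e:growth} the function $u_{X,r}$ is positive and uniformly bounded in $Q_1$. The Evans--Krylov and Schauder estimates \cite{Wang} bound all its derivatives at the origin, and \eqref{e:rough} follows by scaling back.

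Let $\cL\phi:=D_MF(\nabla^2u,x):\nabla^2\phi-\partial_t\phi$. In $P\cap\BB_{4R}$ we have
\[
\cL(\partial_tu)=0,\qquad|\cL(\nabla u)|\le C,\qquad\cL u\ge f\ge c_0.
\]
The first two relations follow by differentiating the equation, and the third from the convexity inequality $D_MF(M,x):M\ge F(M,x)$. Hence there is $c_1\in(0,1)$ such that, for every cylinder $Q_r(Y)\subset\BB_{4R}$,
\[
b_Y(X):=u(X)-c_1\|X-Y\|^2\qquad\text{satisfies}\qquad\cL b_Y\ge c_0/2\quad\text{in }P\cap Q_r(Y).
\]

\begin{lemma}\label{l:comparison}
Let $W\in C(\BB_{3R})$ be such that $W\le0$ on $\{u=0\}$. Suppose that in $P\cap\BB_{3R}$ we have $W\le u^{-2}$, and $\cL W\ge-1$ in the viscosity sense. Then $W\le C\partial_tu$ in $P\cap\BB_R$, with $C$ independent of $W$.
\end{lemma}

\begin{proof}
We first bound $W$ from above. Let $Y\in\BB_{5R/2}$, and suppose that $m:=W(Y)\ge m_0$, where $m_0$ is a large constant. Define $r$ by $c_1r^2/2=(2/m)^{1/2}$. Then $u(Y)\le m^{-1/2}\le r^2$, so that $u\le C_3r^2$ in $\overline Q_r(Y)$ by \eqref{e:growth}. Set
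\[
\mu:=\frac{m}{2C_3r^2},\qquad Z:=W+\mu\,b_Y.
\]
For $m_0$ large, $\cL Z\ge1$ in $P\cap Q_r(Y)$. Moreover $Z(Y)\ge m$, and $Z\le0$ on $\{u=0\}$. By the maximum principle, the maximum of $Z$ over $\overline Q_r(Y)$ is attained at a point $Y'\in P$ of the parabolic boundary. Thus
\begin{equation}\label{e:jump}
W(Y')\ge m+\mu\big(c_1r^2-u(Y')\big).
\end{equation}
In particular $W(Y')\ge m/2$, whence $u(Y')\le(2/m)^{1/2}=c_1r^2/2$. Inserting this in \eqref{e:jump}, we get
\[
W(Y')\ge\Big(1+\frac{c_1}{4C_3}\Big)m,\qquad|Y'-Y|\le Cm^{-1/4}.
\]
If we start from $Y\in\BB_{2R}$ and $m_0$ is large, this step can be iterated indefinitely without leaving $\BB_{5R/2}$, because the displacements add up to at most $Cm_0^{-1/4}$. This is impossible, since $W$ is bounded on that ball. Hence $W\le m_0$ in $\BB_{2R}$.

Now fix $r>0$ such that $\overline Q_r(Y)\subset\BB_{2R}$ for all $Y\in\BB_R$, and fix $\mu\ge4/c_0$ with $\mu c_1r^2/2\ge m_0$. By (H4) and compactness there is $\kappa>0$ such that $\kappa\,\partial_tu\ge m_0+\mu u$ on $\overline\BB_{2R}\cap\{u\ge c_1r^2/2\}$. For $Y\in P\cap\BB_R$ consider
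\[
Z:=W+\mu\,b_Y-\kappa\,\partial_tu\qquad\text{in }P\cap\overline Q_r(Y).
\]
We have $\cL Z\ge1$, and $\limsup Z\le0$ at the points of $\Gamma_u$ because $\partial_tu\ge0$. On the parabolic boundary of $Q_r(Y)$ we have $Z\le0$: this follows from the choice of $\mu$ where $u\le c_1r^2/2$, and from the choice of $\kappa$ elsewhere. Therefore $Z(Y)\le0$, which gives $W(Y)\le\kappa\,\partial_tu(Y)$.
\end{proof}

\begin{proposition}\label{p:hessian}
There is $C_4>0$ such that, in $P\cap\BB_R$,
\begin{equation}\label{e:hessian}
|\nabla u|\le C_4\,\partial_tu,\qquad D^2_{x,t}u\ge-C_4\,\partial_tu\,\Id.
\end{equation}
\end{proposition}

\begin{proof}
The first bound is Lemma~\ref{l:comparison} applied to $\pm c\,\partial_{x_i}u$, with $c$ small. To prove the second, fix $h>0$ small and $s\in[-h,h]$. For $X\in\BB_{3R}$ and $y,z\in\overline B_{R/4}$ define
\begin{align*}
T(X,y,z)&:=2u(x,t)-u(x+y+z,t+s)-u(x-y+z,t-s),\\
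\Theta(y,z)&:=h^2+h^{-2}\big(|y|^4+|z|^2\big),\\
W_h(X)&:=\max_{y,z}\Big(\frac{T(X,y,z)}{\Theta(y,z)}-h\Big)^+.
\end{align*}
Note that $|y|^2+|z|\le\Theta$ and $s^2\le\Theta$. All constants below are independent of $h$ and $s$. The function $W_h$ is continuous, and it vanishes on $\{u=0\}$ since $T\le2u(X)$.

\smallskip
\emph{Step 1. We have $W_h\le C/u$ in $P$.} Since $u$ is Lipschitz, $T(X,y,z)\le T(X,y,0)+C|z|$. Let $Y:=(y,s)$. If $|Y|\le c\,u(X)$ with $c$ small, then $u\ge u(X)/2$ on the segment from $X-Y$ to $X+Y$, and $T(X,y,0)\le C|Y|^2/u(X)$ by \eqref{e:rough}. Otherwise the same bound follows from $T\le2u(X)$. In both cases $T\le C\Theta/u(X)$.

\smallskip
\emph{Step 2. For a suitable constant $\gamma>0$, the function $W:=e^{-\gamma t}(W_h+W_h^2)$ satisfies $\cL W\ge-C$ in $P\cap\BB_{3R}$, in the viscosity sense.} Let $\phi$ be smooth and touch $W$ from above at $X_1=(x_1,t_1)\in P$. If $W(X_1)=0$, then $\phi$ has a local minimum at $X_1$ and $\cL\phi(X_1)\ge0$. So assume that $W(X_1)>0$, and let $(y_1,z_1)$ attain the maximum defining $W_h(X_1)$. If $|y|$ or $|z|$ equals $R/4$, then $T/\Theta\le Ch^2<h$. Hence $y_1,z_1\in B_{R/4}$.

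We freeze the Hessian variable at $M_1:=\nabla^2u(X_1)$, and set
\[
a(x):=D_MF(M_1,x),\qquad\beta(x):=f(x)-F(M_1,x)+a(x):M_1,\qquad J(x):=a(x)^{1/2}a(x_1)^{-1/2}.
\]
By (H3) these functions are bounded in $C^2$, uniformly in $X_1$. By convexity and \eqref{e:obstacle},
\begin{equation}\label{e:support}
a(x):\nabla^2u-\partial_tu\le\beta(x)\qquad\text{a.e. in }\BB_{4R}.
\end{equation}
Equality holds at $X_1$, near which $u$ is smooth. Let $x_\pm:=x_1\pm y_1+z_1$, and define the affine maps $y(x)$, $z(x)$ by
\[
x\pm y(x)+z(x)=x_\pm+J(x_\pm)(x-x_1).
\]
Then $y(x_1)=y_1$ and $z(x_1)=z_1$. Moreover $Dy=\frac12(J(x_+)-J(x_-))$ and $Dz=\frac12(J(x_+)+J(x_-))-J(x_1)$, so that
\[
|Dy|\le C|y_1|,\qquad|Dz|\le C(|y_1|^2+|z_1|).
\]
Consequently $\tilde\Theta(x):=\Theta(y(x),z(x))$ satisfies
\begin{equation}\label{e:theta}
|\nabla\tilde\Theta|+|\nabla^2\tilde\Theta|\le C\tilde\Theta
\end{equation}
at $x_1$. By continuity the same holds, with twice the constant, in a neighbourhood of $x_1$.

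Let $\cL_1:=a(x_1):\nabla^2-\partial_t$ and $\tilde T(X):=T(X,y(x),z(x))$. We have $J(x_\pm)a(x_1)J(x_\pm)^T=a(x_\pm)$. Hence the chain rule, \eqref{e:support} and the boundedness of $\nabla^2u$ give
\[
\cL_1\tilde T(X)\ge2\beta(x_1)-\beta(x_+)-\beta(x_-)-o(1)\ge-C(|y_1|^2+|z_1|)-o(1)
\]
for a.e.\ $X$, where now $o(1)\to0$ as $X\to X_1$. Thus $\cL_1\tilde T\ge-C\tilde\Theta$ a.e.\ near $X_1$.

The function $w:=\tilde T/\tilde\Theta-h$ satisfies $0<w\le W_h$ near $X_1$, and $w(X_1)=W_h(X_1)$. From the identity
\[
\cL_1\tilde T=\tilde\Theta\,\cL_1w+2\langle a(x_1)\nabla\tilde\Theta,\nabla w\rangle+(w+h)\,\cL_1\tilde\Theta
\]
and \eqref{e:theta} we get $\cL_1w\ge-C(1+w+|\nabla w|)$. By Young's inequality, for some constant $\gamma>0$,
\[
\cL_1(w+w^2)\ge(1+2w)\,\cL_1w+2\Lambda^{-1}|\nabla w|^2\ge-\gamma\,(1+w+w^2).
\]
Therefore $\tilde w:=e^{-\gamma t}(w+w^2)$ satisfies $\cL_1\tilde w\ge-C$ a.e.\ near $X_1$. As $\tilde w\in W^{2,1}_\infty$, this holds in the viscosity sense too. Since $\phi$ touches $\tilde w$ from above at $X_1$, we conclude that $\cL\phi(X_1)=\cL_1\phi(X_1)\ge-C$.

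\smallskip
\emph{Step 3. Conclusion.} By the previous steps, Lemma~\ref{l:comparison} applies to $cW$ with $c$ small. So $W_h\le C\partial_tu$ in $P\cap\BB_R$. Given a unit vector $\xi=(e,\sigma)\in\R^{n+1}$, choose $s=h\sigma$, $y=he$ and $z=0$. Then $\Theta\le2h^2$, and
\[
2u(X)-u(X+h\xi)-u(X-h\xi)\le2h^2\big(C\partial_tu(X)+h\big).
\]
We divide by $h^2$ and let $h\downarrow0$.
\end{proof}

The next statement contains the counterpart, in our setting, of the quadratic cleaning estimate in \cite{Col}.

\begin{corollary}\label{c:cleaning}
In a cylindrical neighbourhood $B_r\times(-r',r')$ of the origin we have $\{u=0\}=\{t\le\tau(x)\}$, where $\tau:B_r\to(-r',r')$ is Lipschitz and $\tau-C|x|^2$ is concave. If $(x,\tau(x))\in\Sing(u)$, then
\begin{equation}\label{e:cleaning}
\tau(y)\le\tau(x)+C|y-x|^2\qquad\text{for all }y\in B_r.
\end{equation}
\end{corollary}

\begin{proof}
Take $r':=3C_4r$, with $r$ so small that the closed cylinder lies in $\BB_R$. By \eqref{e:hessian}, $u$ is nondecreasing there in every direction $(e,\sigma)$ with $\sigma\ge C_4|e|$. Since $0\in\Gamma_u$, it follows that $u=0$ for $t\le-C_4|x|$ and $u>0$ for $t>C_4|x|$. By (H4), for small $\lambda>0$ the equation $u(x,\tau_\lambda(x))=\lambda$ defines a smooth function $\tau_\lambda:B_r\to(-2C_4r,2C_4r)$, and $|\nabla\tau_\lambda|\le C_4$. Differentiating twice in a unit direction $e$, and setting $\xi:=(e,\partial_e\tau_\lambda)$, we get
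\[
\partial_{ee}\tau_\lambda=-\frac{\langle D^2_{x,t}u\,\xi,\xi\rangle}{\partial_tu}\le C_4(1+C_4^2).
\]
As $\lambda\downarrow0$, the functions $\tau_\lambda$ decrease to a function $\tau$ with the properties stated in the first assertion.

By semiconcavity $\tau$ has one-sided directional derivatives, and
\[
\tau(y)\le\tau(x)+\tau'(x;y-x)+C|y-x|^2.
\]
Suppose that $\tau'(x;e)>0$ for some unit vector $e$. As $\tau$ is Lipschitz, $\tau>\tau(x)$ in $B_{c\lambda}(x+\lambda e)$ for some $c>0$ and all small $\lambda>0$. Then $|\{u=0\}\cap Q_{2\lambda}(x,\tau(x))|\ge c'\lambda^{n+2}$, and the point is not singular. This proves \eqref{e:cleaning}.
\end{proof}

\subsection{The singular set}
We now combine Proposition~\ref{p:rigid} with Corollary~\ref{c:cleaning}.

\begin{proof}[Proof of Theorem~\ref{t:strata}]
Let $X_0\in\Sing(u)$. We take it as the origin and work in the cylinder of Corollary~\ref{c:cleaning}.

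\smallskip
(i) We first check that $\partial_tu(X)\to0$ as $X\to0$ in $P$. By \eqref{e:hessian}, $\partial_{tt}u\ge-C$ in $P$. So for $X\in P$ near the origin and $h>0$ small,
\[
\partial_tu(X)\le h^{-1}u(x,t+h)+Ch.
\]
We let $X\to0$ and then $h\downarrow0$, using that $u(0,h)=o(h)$ by Theorem~\ref{t:unique}.

Let now $X_j\in\Sing(u)$ with $X_j\to0$, let $\sigma_j\to0$, and let $v$ be a subsequential limit of $u_{X_j,\sigma_j}$. By what we have just proved, $v$ does not depend on $t$. By \eqref{e:cleaning}, the rescalings are eventually positive on every compact subset of $\{t>C|x|^2\}$. Hence $v$ solves \eqref{e:limit} in this set, and therefore in all of $\R^{n+1}$. Lemma~\ref{l:blowup} gives $v\in\cP(0)$.

Given any $s_j\to0$, set $r_j:=s_j+\|X_j\|^{1/2}$. Since $\|X_j\|/r_j\to0$, Theorem~\ref{t:unique} shows that $u_{X_j,r_j}\to p_{X_0}$. Proposition~\ref{p:rigid} applies along every subsequence on which $u_{X_j,s_j}$ converges, and we conclude that
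\begin{equation}\label{e:uniform}
u_{X_j,s_j}\to p_{X_0}\qquad\text{whenever }X_j\in\Sing(u),\ X_j\to X_0,\ s_j\to0.
\end{equation}
Choosing $s_j$ so small that $\|u_{X_j,s_j}-p_{X_j}\|_{L^\infty(Q_1)}\le1/j$, we find that $p_{X_j}\to p_{X_0}$. Then \eqref{e:uniform} gives $u_{X_j,s_j}-p_{X_j}\to0$ for every sequence $s_j\to0$. Since $X_0$ is arbitrary, \eqref{e:expansion} is uniform on compact subsets of $\Sing(u)$.

\smallskip
(ii) Let $X_0\in S_k$, and let $\Sigma\subset B_r$ be the spatial projection of a compact neighbourhood of $X_0$ in $\Sing(u)$. Exchanging the roles of the two points in \eqref{e:cleaning}, we get
\begin{equation}\label{e:quadratic}
|\tau(x)-\tau(y)|\le C|x-y|^2\qquad\text{for all }x,y\in\Sigma.
\end{equation}
For $x\in\Sigma$ let $P_x(z):=p_{(x,\tau(x))}(z-x)$. Let $x,y\in\Sigma$ and $\ell:=|x-y|$. By (i) and \eqref{e:quadratic}, both $P_x$ and $P_y$ differ from $u(\cdot,\tau(x))$ by $o(\ell^2)$ in $B_\ell(x)$, uniformly in $x$ and $y$. Hence
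\[
|\nabla^i(P_x-P_y)(x)|=o(\ell^{2-i}),\qquad i=0,1,2.
\]
Whitney's extension theorem provides $g\in C^2(\R^n)$ with $\nabla g=0$ on $\Sigma$ and $\nabla^2g(0)=\nabla^2p_{X_0}$. This matrix has rank $n-k$. By the implicit function theorem, up to shrinking the neighbourhood, $\Sigma$ is contained in a $k$-dimensional $C^1$ graph $\mathcal N\subset\R^n$. By \eqref{e:quadratic} and Whitney's theorem again, $\tau|_\Sigma$ has a $C^1$ extension to $\R^n$. The graph of this extension over $\mathcal N$ is the required submanifold.

\smallskip
(iii) By \eqref{e:quadratic}, the map $x\mapsto(x,\tau(x))$ is Lipschitz from $\Sigma$ to $\R^{n+1}$ endowed with the parabolic distance. Since $\cH^k(\Sigma)<\infty$ and $k\le n-1$, the claim follows.

\smallskip
(iv) Let $k\ge1$. As $S_k$ is covered by countably many of the neighbourhoods above, it is enough to consider one of them. Using the graph coordinates of $\mathcal N$, we may assume that $\Sigma$ is a compact subset of $\R^k$ on which \eqref{e:quadratic} holds.

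Fix $m\in\mathbb N$, and consider the cubes $D$ of a grid of side $\ell$ which meet $\Sigma$. Their number is at most $C\ell^{-k}$. Call $D$ good if each of its $m^k$ congruent subcubes meets $\Sigma$, and bad otherwise. A bad cube satisfies $|D|\le m^k|D\setminus\Sigma|$. Since $\Sigma$ is compact, $\sum_D|D\setminus\Sigma|\to0$ as $\ell\downarrow0$. So the number of bad cubes is $o(\ell^{-k})$.

Let $I_D$ be the smallest interval containing $\tau(\Sigma\cap D)$. By \eqref{e:quadratic} we always have $|I_D|\le C\ell^2$. If $D$ is good, any two points of $\Sigma\cap D$ are joined by a chain of at most $Cm$ points of $\Sigma$ with steps at most $C\ell/m$. In this case \eqref{e:quadratic} gives $|I_D|\le C\ell^2/m$. Therefore
\[
\limsup_{\ell\downarrow0}\sum_D|I_D|^{k/2}\le Cm^{-k/2},\qquad
\limsup_{\ell\downarrow0}\sum_D\ell^{k-2}|I_D|\le Cm^{-1}.
\]
Both limits vanish, because $m$ is arbitrary. The first gives $\cH^{k/2}(\tau(\Sigma))=0$. If $k\ge2$, then for every $t$
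\[
\cH^{k-2}\big(\Sigma\cap\{\tau=t\}\big)\le C\liminf_{\ell\downarrow0}\sum_D\ell^{k-2}\chi_{I_D}(t),
\]
and the right hand side vanishes for a.e.\ $t$ by Fatou's lemma. This proves (iv).

\smallskip
Finally, let $n\le3$. The stratum $S_0$ is countable by (ii), and the projections of $S_1$ and $S_2$ on the time axis have zero Lebesgue measure by (iv). Hence for almost every time all free boundary points are regular, and Proposition~\ref{p:regular} gives the last assertion.
\end{proof}

\end{document}
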